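# Rigidity of Calkin algebras in the Mathias and Laver models

Claude

*Autonomous unpublished manuscript*

**Abstract.** In §§1–2 we prove that every automorphism of the Calkin algebra is inner in the Mathias model and in the Laver model. In both models $\mathcal P(\omega)/\mathrm{fin}$ has nontrivial automorphisms (§3). So the rigidity of the Calkin algebra does not imply that of its commutative counterpart. The same proof shows that in these models the Calkin algebras of $\ell_p$ ($1<p<\infty$) and of $c_0$ have only inner automorphisms.

## Introduction

The following two rigidity principles have long been studied side by side.

> **(Triv 1)** Every automorphism of $\mathcal P(\omega)/\mathrm{fin}$ is induced by a bijection between two cofinite subsets of $\omega$.
>
> **(Triv 2)** Every automorphism of the Calkin algebra $B(\ell_2)/K(\ell_2)$ is inner.

The second goes back to a question of Brown, Douglas and Fillmore [BDF]. The continuum hypothesis refutes both ([Ru], [PhWe]). Shelah [Sh-b] proved (Triv 1) consistent. Farah [Fa] derived (Triv 2) from the open coloring axiom, which also implies (Triv 1) [DFV]. Farah and Shelah [FaSh] found a model in which (Triv 1) holds and (Triv 2) fails. The survey [FGVV] describes the area.

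One combination is left: can (Triv 2) hold while (Triv 1) fails? As far as we know this has remained open. We show that it happens in two classical models. By the *Mathias model* and the *Laver model* we mean the extensions of a model of CH by the countable support iteration, of length $\omega_2$, of the corresponding forcing.

**Proposition A.** *The following hold in the Mathias model and in the Laver model.*

1. *If $X=\ell_p$ with $1<p<\infty$, or $X=c_0$, then every automorphism of the complex algebra $B(X)/K(X)$ is inner. In particular every $*$-automorphism of the Calkin algebra is implemented by a unitary.*
2. *The algebra $\mathcal P(\omega)/\mathrm{fin}$ has a nontrivial automorphism.*

The new assertion is (1). For $X\ne\ell_2$ we know of no earlier proof that it is consistent. For $X=\ell_2$ our proof is independent of [Fa], and needs no stability theorem for approximate homomorphisms.

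Part (2) belongs to the work of Shelah and Steprāns [ShSt] and of Brian and Dow [BrDo], and we prove it in §3 only for completeness. Brian and Dow also show that in the Mathias model every automorphism of $\mathcal P(\omega)/\mathrm{fin}$ is trivial below some infinite set.

Our method comes from Shelah's work on the Ax–Kochen theorem [Sh405, §1]. There an isomorphism of ultraproducts is reflected to an intermediate model and applied to one generic element. After the image of that element has been named, one is still free to decide how the element relates to the old model. The isomorphism must follow each such decision, and this forces it to be definable, first in a weak sense and then outright.

Here the generic element is a pair of operators $u,v$ built from a Mathias or Laver real. The freedom is that one old operator $G$ can be forced to satisfy $uGv=a$, modulo compact operators, for any old contraction $a$ we choose. A homomorphism then satisfies
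$$\Phi(a)=\Phi(u)\,\Phi(G)\,\Phi(v),$$
and the three factors on the right were named before $a$ was chosen. This explains the contrast with $\mathcal P(\omega)/\mathrm{fin}$, which has no elements that move one part of $\omega$ to another.

The closest earlier use of names in a countable support iteration to obtain projective liftings is in [FaSh] and [Gh], for quotients of products. Our 1.9 is modelled on that argument. The facts about iterations which it needs are proved in an appendix.

## 1. Obstructing undefinable homomorphisms

### 1.1 Discussion

Fix $X$ as in Proposition A, and put $\mathcal B=B(X)$ and $\mathcal K=K(X)$. We separate the set theory from the analysis by means of liftings. A *lifting* of a map $\Phi:\mathcal B/\mathcal K\to\mathcal A/\mathcal J$ is a function $\mathcal B\to\mathcal A$ which induces $\Phi$.

A *Borel quotient* is an algebra $\mathcal A/\mathcal J$, where $\mathcal A$ is a complex algebra on a Borel set of reals, the operations are Borel, and $\mathcal J$ is a Borel ideal. We will see in 1.4 that $\mathcal B/\mathcal K$ is one.

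### 1.2 The main results on liftings

**Proposition B.** *In the Mathias model and in the Laver model, every algebra homomorphism from $\mathcal B/\mathcal K$ into a Borel quotient has a Borel lifting.*

**Proposition C** (ZFC). *An automorphism of $\mathcal B/\mathcal K$ with a Borel lifting is inner.*

We prove Proposition B in this section and Proposition C in §2. For $*$-automorphisms of the Calkin algebra, Proposition C is known from [Fa].

### 1.3 Propositions B and C imply Proposition A(1)

Only the last sentence of A(1) needs comment. If $a\mapsto yay^{-1}$ preserves adjoints in the Calkin algebra, then $y^*y$ is central. It is therefore a scalar, and $y$ is a multiple of a unitary.

### 1.4 Context

Let $(e_n)$ be the usual basis of $X$. For $B\subseteq\omega$ let $P_B$ be the coordinate projection, and let $Q_n=P_{[0,n)}$. We identify operators with their matrices.

The basis is monotone and shrinking. Hence $\|a\|=\sup_n\|Q_naQ_n\|$, and $a$ is compact if and only if $Q_naQ_n\to a$ in norm. It follows that the norm is a lower semicontinuous function of the entries, and that $\mathcal B$, $\mathcal K$ and multiplication are Borel.

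We write $\equiv$ for congruence modulo $\mathcal K$ or $\mathcal J$. The notation $\Phi(a)\equiv b$ means that $b$ represents the image of the class of $a$. For a partial injection $\sigma$ of $\omega$, the *partial permutation* $T_\sigma$ sends $e_n$ to $e_{\sigma(n)}$ for $n\in\operatorname{dom}\sigma$, and kills the other $e_n$.

Let $\mathbb Q$ be Mathias forcing or Laver forcing. A condition $r$ determines a closed set $[r]$ of strictly increasing sequences.

- For a Mathias condition $(s,A)$, it consists of the enumerations of the infinite sets between $s$ and $s\cup A$.
- For a Laver tree of increasing sequences, it consists of the branches.

In both cases $r'$ is stronger than $r$ exactly when $[r']\subseteq[r]$.

Let $V$ be the ground model and $V_\delta$ the model at stage $\delta$. We use three standard facts.

**(F1)** For $\delta<\omega_2$, the final model is a generic extension of $V_\delta$ by the countable support iteration of $\mathbb Q$ of length $\omega_2$, as defined in $V_\delta$ [Ba].

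**(F2)** For every set $\Gamma$ of reals in the final model there are arbitrarily large $\delta<\omega_2$ such that $\Gamma_\delta=\Gamma\cap V_\delta$ belongs to $V_\delta$ and
$$(H(\omega_1)^{V_\delta},\in,\Gamma_\delta)\prec(H(\omega_1),\in,\Gamma).$$
This is the usual closing-off argument, from CH in the intermediate models and the $\aleph_2$-chain condition; compare [BlSh].

**(F3)** The final model has the Laver property over $V$ [BaJu]. That is, let $(Y_n)\in V$ be a sequence of finite sets, and let $f\in\prod_nY_n$. Then there is a sequence $(S_n)\in V$ with $|S_n|\le n+1$ and $f(n)\in S_n$ for all $n$.

Fact (F3) is needed only in §3.

### 1.5 Definition

Let $I$ be the set of finite strictly increasing sequences from $\omega$. Consider the space of the same kind as $X$ whose basis is indexed by $\omega\times I$. We identify it with $X$ by a fixed bijection of the bases.

For $t\in I$ let $i_t$ embed $X$ onto the coordinates $\omega\times\{t\}$, and let $i_t'$ be the coordinate map back. A bounded family $(G_t)_{t\in I}$ in $\mathcal B$ gives a block diagonal operator
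$$G=\sum_t i_tG_ti_t'.$$

Let $x\in\omega^\omega$ be strictly increasing. Read $Q_{x(j)}$ as $0$ for $j<0$, and put
$$R_j=Q_{x(j)}-Q_{x(j-1)},\qquad R_j^+=R_{j-1}+R_j+R_{j+1},\qquad t(j)=x{\upharpoonright}(j+3).$$
Define
$$v_x=\sum_j i_{t(j)}R_j,\qquad u_x=\sum_j R_j^+\,i'_{t(j)}.$$
Then $v_x$ is a partial permutation, and $u_x$ is a sum of three partial permutations. Both depend on $x$ in a Borel way.

Cutting an operator into tridiagonal form is a familiar device; see [Fa]. Placing the pieces in distant copies of the space recalls the proof of Voiculescu's theorem [Vo].

### 1.6 Lemma

*Let $a\in\mathcal B$, and suppose that the numbers*
$$\alpha_j=\|Q_{x(j+1)}(G_{t(j)}-a)Q_{x(j+1)}\|,$$
$$\beta_j=\|(1-Q_{x(j+1)})aQ_{x(j)}\|+\|Q_{x(j)}a(1-Q_{x(j+1)})\|$$
*are summable. Then $u_xGv_x\equiv a$.*

*Proof.* The $t(j)$ are distinct, so $u_xGv_x=\sum_jR_j^+G_{t(j)}R_j$. Hence
$$u_xGv_x-a=\sum_j\Big(R_j^+(G_{t(j)}-a)R_j-(1-R_j^+)aR_j\Big).$$
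We have $1-R_j^+=(1-Q_{x(j+1)})+Q_{x(j-2)}$. So for $j\ge2$ the $j$-th term has norm at most $\alpha_j+\beta_j+\beta_{j-2}$. Every term has finite rank. ∎

### 1.7 Lemma

*For every $r\in\mathbb Q$ there are $G\in\mathcal B$ and a Borel map $a\mapsto r_a$, from the unit ball of $\mathcal B$ to the conditions stronger than $r$, such that $u_xGv_x\equiv a$ for all $x\in[r_a]$.*

*Proof.* Let $\mathcal D$ be the countable set of finitely supported matrices of norm at most 1 with entries in $\mathbf Q+i\mathbf Q$. It is dense among all finitely supported contractions. Put
$$\beta(n,k)=\|(1-Q_k)aQ_n\|+\|Q_na(1-Q_k)\|.$$
For fixed $n$ this decreases to $0$ as $k\to\infty$.

*Mathias forcing.* Let $r=(s,A)$. Let $(H_k)_{k\in A}$ list each member of $\mathcal D$ infinitely often. Put $G_t=H_k$ if $t$ ends with $k\in A$, and $G_t=0$ otherwise.

Given $a$, let $k_0=\min A$. Let $k_{l+1}$ be the least $k\in A$ above $k_l$ with
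$$\|H_k-Q_{k_l}aQ_{k_l}\|\le2^{-l}\qquad\text{and}\qquad\beta(k_l,k)\le2^{-l}.$$
Put $r_a=(s,\{k_l:l<\omega\})$. If $x\in[r_a]$ and $j\ge|s|$, then $x(j)=k_l$ for some $l\ge j-|s|$. It follows that $\alpha_j,\beta_j\le2^{-l}$.

*Laver forcing.* At each node of $r$ extending the stem, label the immediate successors $t$ by matrices $G_t\in\mathcal D$, using each matrix infinitely often. Put $G_t=0$ for all other $t$.

Given $a$, prune $r$ above its stem as follows. Let $t$ be a retained node of length $l$ with last entry $n$, where $n=0$ if $l=0$. Retain its successor $t^\frown k$ when
$$\|G_{t^\frown k}-Q_naQ_n\|\le2^{-l}\qquad\text{and}\qquad\beta(n,k)\le2^{-l}.$$
Infinitely many successors qualify, so we obtain a condition $r_a$. On any of its branches, $\alpha_j,\beta_j\le2^{-j}$ for large $j$.

In both cases 1.6 applies. ∎

The conclusion about $[r_a]$ is a $\mathbf\Pi^1_1$ statement, so it also holds for generic $x$.

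### 1.8 Reflecting a homomorphism

We begin the proof of Proposition B. In the final model let $\Phi:\mathcal B/\mathcal K\to\mathcal A/\mathcal J$ be a homomorphism, and put
$$\Gamma=\{(a,b):\Phi(a)\equiv b\}.$$
Choose $\delta$ as in (F2), so large that $V_\delta$ contains codes for $\mathcal A$ and $\mathcal J$. Until the end of 1.9 we work in $V_\delta$.

Let $\mathbb P$ be the iteration given by (F1), let $\bar m=(m_\beta)_{\beta<\omega_2}$ be its sequence of generic reals, and write $m=m_0$. There are $p\in\mathbb P$ and names $\dot\Gamma,\dot y,\dot z$ such that $p$ forces:

> $\dot\Gamma$ describes a homomorphism, $\Gamma_\delta\subseteq\dot\Gamma$, and both $(u_m,\dot y)$ and $(v_m,\dot z)$ belong to $\dot\Gamma$.

We now use the notation of the appendix. Take a countable elementary submodel $M$ containing these objects, and let $S=M\cap\omega_2$. By A2 there is a scheme $g$ on $S$ all of whose points are generic over $M$, with $p$ in the associated filter. Evaluating $\dot y$ and $\dot z$ gives Borel functions $y,z:[g]\to\mathcal A$.

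The first coordinate of $g$ is a single condition $r\in\mathbb Q$. Apply 1.7 to $r$, obtaining $G$ and $a\mapsto r_a$. Fix $G'$ with $(G,G')\in\Gamma_\delta$. For a contraction $a$ and $b\in\mathcal A$, define the Borel set
$$D(a,b)=\{\bar x\in[g]:x_0\in[r_a]\text{ and }y(\bar x)\,G'\,z(\bar x)\equiv b\}.$$

The main point is the following.

> **(†)** Let $a$ be a contraction and $(a,b)\in\Gamma_\delta$. Then $\mathbb P$ forces: if $\bar m{\upharpoonright}S\in[g]$ and $m\in[r_a]$, then $\bar m{\upharpoonright}S\in D(a,b)$.

Indeed, by A1 the first hypothesis puts $p$ in the generic filter. It also makes $y(\bar m{\upharpoonright}S)$ and $z(\bar m{\upharpoonright}S)$ the values of $\dot y$ and $\dot z$. The second hypothesis gives $u_mGv_m\equiv a$. Now apply the homomorphism described by $\dot\Gamma$.

### 1.9 Weak definability

**Proposition.** *For a contraction $a$ and $b\in\mathcal A$, the following are equivalent in $V_\delta$.*

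1. *$(a,b)\in\Gamma_\delta$.*
2. *There are a countable $S'$ with $S\subseteq S'\subseteq\omega_2$, and a scheme $g'$ on $S'$, such that $\bar x{\upharpoonright}S\in D(a,b)$ for every $\bar x\in[g']$.*

*Consequently $\Gamma_\delta$ is a $\mathbf\Sigma^1_2$ set in $V_\delta$.*

*Proof.* Assume (1). Replace the first coordinate of $g$ by $r_a$, and call the new scheme $g_a$. By (†), its condition $p_{g_a}$ forces $\bar m{\upharpoonright}S\in D(a,b)$.

Apply A2 to $p_{g_a}$, with a countable model $M'$ which also contains $S$ and a code for $D(a,b)$. This gives a scheme $g'$ on $S'=M'\cap\omega_2$. For each $\bar x\in[g']$, the corresponding extension of $M'$ satisfies $\bar x{\upharpoonright}S\in D(a,b)$. By Borel absoluteness this is true, and we have (2).

Assume (2). The property of $g'$ is $\mathbf\Pi^1_1$, so $p_{g'}$ forces $\bar m{\upharpoonright}S\in D(a,b)$. Choose $b_0$ with $(a,b_0)\in\Gamma_\delta$. By (†), $p_{g'}$ also forces $\bar m{\upharpoonright}S\in D(a,b_0)$. Hence $b\equiv b_0$, and (1) follows.

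It remains to compute the complexity of (2). Only the isomorphism type of $(S',<)$ over $S$ matters. For $\beta\in S\cup\{\omega_2\}$, consider the gap consisting of the ordinals below $\beta$ and above all members of $S\cap\beta$. Since $S=M\cap\omega_2$, this gap is uncountable if $\beta$ has uncountable cofinality, and is empty otherwise.

Thus the possible types are exactly the countable well-orders extending $S$ which put no new point into an empty gap. These form a $\mathbf\Pi^1_1$ class, with a real parameter coding $S$ and its empty gaps. The requirements on the Borel codes for $g'$ are also $\mathbf\Pi^1_1$. So (2) is $\mathbf\Sigma^1_2$.

Finally, $(a,b)\in\Gamma_\delta$ if and only if $(a/N,b/N)\in\Gamma_\delta$ for some positive integer $N\ge\|a\|$. ∎

### 1.10 Definability

Let $\theta$ be a $\Sigma^1_2$ formula, with a parameter from $V_\delta$, which defines $\Gamma_\delta$ there. By the elementarity in (F2), it defines $\Gamma$ in the final model. The final model therefore satisfies
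$$\exists b,b'\ \big(\theta(u_m,b)\wedge\theta(v_m,b')\big).$$
By Shoenfield's theorem, so does $V_\delta[m]$. We have thus removed the tail of the iteration.

Return to $V_\delta$. Some condition of $\mathbb Q$ forces the displayed statement. Choose names for the witnesses, and a countable elementary submodel containing the condition and the names. By A3 there is a stronger condition $r$ all of whose points are generic over that submodel.

Evaluating the names gives Borel functions $h,h'$ on $[r]$. Since $\Sigma^1_2$ statements are upward absolute from countable transitive models,
$$(u_x,h(x))\in\Gamma_\delta\quad\text{and}\quad(v_x,h'(x))\in\Gamma_\delta\qquad\text{for every }x\in[r].$$

Apply 1.7 once more, to this $r$. We get a new operator $G$ and a new map $a\mapsto r_a$. Fix $G'$ with $(G,G')\in\Gamma_\delta$, and let $x(a)$ be the leftmost point of $[r_a]$. Then
$$F(a)=h(x(a))\,G'\,h'(x(a))$$
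is a Borel function on the unit ball, and $(a,F(a))\in\Gamma_\delta$ for every contraction $a$. Extend $F$ to $\mathcal B$ by scaling.

So $V_\delta$ satisfies that $\Gamma_\delta$ contains the graph of a total Borel function. By (F2), the same holds for $\Gamma$ in the final model. This proves Proposition B. ∎

## 2. Definable automorphisms are inner

### 2.1 Discussion

We prove Proposition C. Let $\Phi$ be an automorphism of $\mathcal B/\mathcal K$ with a Borel lifting $F$. These hypotheses survive composition with an inner automorphism.

By two such compositions we make $\Phi$ fix first the projections $P_B$, and then all partial permutations. The operators $u_x,v_x$ of §1 then show that $\Phi$ is the identity.

The first lemma is due to Johnson and Parrott [JoPa] in the Hilbert case. The second uses the stabilizer method of [Sh-b], [Ve] and [Fa].

### 2.2 Lemma

*If $aP_B\equiv P_Ba$ for every $B\subseteq\omega$, then $a$ is congruent to a diagonal operator.*

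*Proof.* Subtract the diagonal of $a$, and suppose that what remains is not compact. Then there are $\varepsilon>0$ and disjoint finite intervals $J_l$ with $\|P_{J_l}aP_{J_l}\|>\varepsilon$.

The average of $P_BaP_{J_l\setminus B}$ over all $B\subseteq J_l$ is $\frac14P_{J_l}aP_{J_l}$. So some $B_l\subseteq J_l$ gives norm greater than $\varepsilon/4$. For $B=\bigcup_lB_l$, the operator $P_Ba(1-P_B)$ is not compact. This contradicts the hypothesis. ∎

### 2.3 Lemma

*There are a set $A=\{n_0<n_1<\cdots\}$, disjoint finite intervals $J_k$, and uniformly bounded nonzero idempotents $q_k=P_{J_k}q_kP_{J_k}$, such that*
$$\Phi(P_B)\equiv\sum_{n_k\in B}q_k\qquad\text{for all }B\subseteq A.$$

*Proof.* The rows and columns of $F(P_B)$ are Borel functions of $B$, with values in the separable spaces $X^*$ and $X$. So they are norm continuous on a comeager subset of $\mathcal P(\omega)$. That subset contains $\{C_*\cup B:B\subseteq A_*\}$ for some infinite $A_*$ and some $C_*$ disjoint from it.

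For $B\subseteq A_*$ put $f(B)=F(P_{C_*\cup B})-F(P_{C_*})$. Then $\Phi(P_B)\equiv f(B)$. For each $N$, the functions $Q_Nf(B)$ and $f(B)Q_N$ are norm continuous in $B$.

We choose $n_0<n_1<\cdots$ in $A_*$, integers $N_0<N_1<\cdots$, and sets $C_k\subseteq A_*\cap(n_k,n_{k+1})$. Write $A=\{n_k:k<\omega\}$ and $h(B)=f(B\cup\bigcup_kC_k)$ for $B\subseteq A$. We require the following of each difference $E=h(B)-h(B')$.

- **(a$_k$)** If $B\triangle B'\subseteq\{n_0,\dots,n_k\}$, then $\|(1-Q_{N_k})E\|$ and $\|E(1-Q_{N_k})\|$ are at most $2^{-k}$.
- **(b$_k$)** If $B\triangle B'\subseteq\{n_l:l>k\}$, then $\|Q_{N_k}E\|$ and $\|EQ_{N_k}\|$ are at most $2^{-k}$.

Suppose that $n_k$ is given. For $s,s'\subseteq A_*\cap[0,n_k]$ and $Z\subseteq A_*\setminus[0,n_k]$, the operator $f(s\cup Z)-f(s'\cup Z)$ is compact. Consider, for each $N$, the set of $Z$ for which all these operators satisfy the bounds in (a$_k$), with $N$ in place of $N_k$. These sets are closed, increase with $N$, and cover the space of all $Z$.

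By the Baire category theorem one of them contains a basic open set. This determines $N_k$ and a finite initial pattern $C_k$ for $Z$. Choose $n_{k+1}$ beyond the pattern, and so large that uniform continuity gives (b$_k$).

Put $J_k=[N_{k-1},N_k)$, with $N_{-1}=0$, and
$$q_k=P_{J_k}\big(h(\{n_k\})-h(\emptyset)\big)P_{J_k}.$$
Given $B\subseteq A$, let $B_k=B\setminus n_k$ and $E_k=h(B_k)-h(B_{k+1})$. Each $E_k$ is compact, and it is zero unless $n_k\in B$. Entrywise,
$$h(B)-h(\emptyset)=\sum_kE_k.$$

Let $n_k\in B$ with $k\ge1$. By (a$_k$) and (b$_{k-1}$), $E_k$ is within $O(2^{-k})$ of $P_{J_k}E_kP_{J_k}$. By (b$_k$), the latter is within $O(2^{-k})$ of $q_k$. Hence
$$\Phi(P_B)\equiv h(B)-h(\emptyset)\equiv\sum_{n_k\in B}q_k.$$

Taking $B=A$ shows that the $q_k$ are uniformly bounded and that $\|q_k^2-q_k\|\to0$. By the holomorphic functional calculus we may change each $q_k$ by $o(1)$, within its block, to make it idempotent. Since $\Phi$ is injective, only finitely many $q_k$ vanish. Discard those indices. ∎

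### 2.4 Fixing the diagonal

**Lemma.** *After composition with an inner automorphism, $\Phi$ fixes every $P_B$.*

*Proof.* Use the notation of 2.3. Choose a unit vector $\eta_k$ in the range of $q_k$. Composing a norming functional for $\eta_k$ with $q_k$ gives uniformly bounded functionals $\eta_k^*$ with $\eta_k^*q_k=\eta_k^*$ and $\eta_k^*(\eta_k)=1$. Since the $J_k$ are disjoint,
$$we_k=\eta_k,\qquad w'\xi=\sum_k\eta_k^*(\xi)e_k$$
define bounded operators, and $w'w=1$.

The idempotent $ww'$ lies below $\Phi(P_A)$ and commutes with every $\Phi(P_B)$. By 2.2, its preimage under $\Phi$ is represented by $P_{B_0}$ for some $B_0\subseteq A$. Comparing the blocks of $ww'$ and $\sum_{n_k\in B_0}q_k$ shows that $A\setminus B_0$ is finite. Thus $\Phi(P_A)\equiv ww'$.

Let $\nu(k)=n_k$. Multiplying the formula in 2.3 by $ww'$ gives
$$\Phi(P_{\nu[B]})\equiv wP_Bw'\qquad\text{for all }B\subseteq\omega.$$
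In $\mathcal B/\mathcal K$, the element $y=w'\Phi(T_\nu)$ has inverse $\Phi(T_{\nu^{-1}})w$. Moreover,
$$y\,\Phi(P_B)\,y^{-1}\equiv w'\,\Phi(P_{\nu[B]})\,w\equiv P_B.\qquad∎$$

### 2.5 Fixing the partial permutations

**Lemma.** *After a further composition with an inner automorphism, $\Phi$ fixes every $T_\sigma$.*

*Proof.* We may assume that $\Phi$ fixes every $P_B$. Then $T_{\sigma^{-1}}\Phi(T_\sigma)$ commutes with every $P_B$, so by 2.2
$$\Phi(T_\sigma)\equiv T_\sigma d_\sigma$$
for a diagonal operator $d_\sigma$. For $n\in\operatorname{dom}\sigma$ we may take $d_\sigma(n)$ to be the $(\sigma(n),n)$ entry of $F(T_\sigma)$. This is Borel in $\sigma$. Since $\Phi$ is multiplicative,
$$d_\sigma(n)-d_\tau(n)\to0\quad\text{along }\{n:\sigma(n)=\tau(n)\},\tag{1}$$
$$d_{\tau\sigma}(n)-d_\tau(\sigma(n))\,d_\sigma(n)\to0\quad\text{along }\operatorname{dom}(\tau\sigma).\tag{2}$$

Say that $c:\omega^2\to\mathbf C$ *fits $\sigma$ within $\varepsilon$* if
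$$\limsup_{n\in\operatorname{dom}\sigma}|d_\sigma(n)-c(n,\sigma(n))|\le\varepsilon.$$

*Step 1: for each $\varepsilon>0$, countably many functions suffice to fit every $\sigma$ within $2\varepsilon$.*

Let $O$ be a basic open subset of the Polish group $\mathrm{Sym}(\omega)$. Whenever some $\tau\in O$ sends $n$ to $k$, choose $c_O(n,k)$ so that
$$\{\tau\in O:\tau(n)=k,\ |d_\tau(n)-c_O(n,k)|<\varepsilon\}$$
is nonmeager. Put $c_O(n,k)=0$ for the other pairs.

Fix $\sigma$. By (1), $\mathrm{Sym}(\omega)$ is the union over $N$ of the Borel sets
$$\{\tau:|d_\tau(n)-d_\sigma(n)|\le\varepsilon\text{ whenever }n\ge N\text{ and }\tau(n)=\sigma(n)\}.$$
One of these is comeager in some $O$. For all large $n\in\operatorname{dom}\sigma$, some $\tau\in O$ sends $n$ to $\sigma(n)$. Intersecting the comeager set with the nonmeager set above shows that $c_O$ fits $\sigma$ within $2\varepsilon$.

*Step 2: a single $c_O$ fits every $\sigma$ within $3\varepsilon$.*

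Otherwise, for each $O$ choose $\sigma_O$ with infinitely many pairs $(n,\sigma_O(n))$ at which the error of $c_O$ exceeds $3\varepsilon$. Build one partial injection $\sigma$ which contains infinitely many of these pairs for each $O$. By (1), no $c_O$ fits $\sigma$ within $2\varepsilon$. This contradicts Step 1.

*Step 3: a single $c$ fits every $\sigma$ within $0$.*

Let $c_l$ fit every $\sigma$ within $2^{-l}$. Any set of pairs $(n,k)$ on which $\min(n,k)$ is unbounded contains an infinite partial injection. So there are $M_0<M_1<\cdots$ such that
$$|c_l(n,k)-c_{l'}(n,k)|\le3\cdot2^{-l'}\qquad\text{for }l'\le l\text{ and }\min(n,k)\ge M_l.$$
Put $c(n,k)=c_l(n,k)$ when $M_l\le\min(n,k)<M_{l+1}$, and $c(n,k)=1$ when $\min(n,k)<M_0$. This $c$ is as required.

*Step 4: $c$ is asymptotically a quotient.*

Each $d_\sigma$ is bounded. So $c(n,k)$ is bounded for large $\min(n,k)$, since otherwise an infinite partial injection would witness the failure. Also $c(n,n)\to1$. Next,
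$$c(n,n'')-c(n',n'')\,c(n,n')\to0\qquad\text{as }\min(n,n',n'')\to\infty.\tag{3}$$
For if not, choose infinitely many offending triples, each lying entirely above the preceding one. They define partial injections $\sigma:n\mapsto n'$ and $\tau:n'\mapsto n''$ which violate (2).

Taking $n''=n$ in (3) shows that $|c(n,k)|$ is also bounded away from $0$ for large $\min(n,k)$. Fix a nonprincipal ultrafilter on $\omega$. For large $n$ let $1/\lambda_n$ be the limit of $c(n,k)$ in $k$ along this ultrafilter, and put $\lambda_n=1$ for the remaining $n$. Then $\lambda$ is an invertible diagonal operator, and (3) gives
$$c(n,n')-\lambda_{n'}/\lambda_n\to0\qquad\text{as }\min(n,n')\to\infty.$$
Therefore $\Phi(T_\sigma)\equiv\lambda T_\sigma\lambda^{-1}$ for every $\sigma$. ∎

### 2.6 Lemma

*An endomorphism $\Phi$ of $\mathcal B/\mathcal K$ which fixes every partial permutation is the identity.*

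*Proof.* Fix $a\in\mathcal B$. In 1.5 take $G_t=a$ for all $t$. Choose $\Delta$ with $\Phi(G)\equiv G+\Delta$.

For $i,j\in\omega$, the operator $P_{\{i\}\times I}\,G\,P_{\{j\}\times I}$ is a scalar multiple of a partial permutation. It is fixed by $\Phi$, and so are its two outer factors. Hence
$$\Delta_n=P_{[0,n)\times I}\,\Delta\,P_{[0,n)\times I}$$
is compact for every $n$. In particular $\|i_t'\Delta_n\|$ and $\|\Delta_ni_t\|$ tend to $0$ as $t$ leaves the finite subsets of $I$.

Construct an increasing sequence $x$ recursively. Given $x{\upharpoonright}(l+2)$, take $x(l+2)$ so large that, in the notation of 1.5 and 1.6,
$$\beta_{l+1}\le2^{-l},\qquad\|i'_{t(l)}\Delta_{x(l+1)}\|\le4^{-l},\qquad\|\Delta_{x(l+1)}i_{t(l)}\|\le4^{-l}.$$
All the $\alpha_j$ vanish, so $u_xGv_x\equiv a$ by 1.6. On the other hand,
$$u_x\Delta v_x=\sum_{j,j'}R_{j'}^+\,i'_{t(j')}\,\Delta\,i_{t(j)}R_j.$$
In a term with $\max(j,j')=l$ we may replace $\Delta$ by $\Delta_{x(l+1)}$. So there are $2l+1$ such terms, each of finite rank and of norm at most $4^{-l}$. Thus $u_x\Delta v_x$ is compact.

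Since $\Phi$ fixes $u_x$ and $v_x$, we conclude that $\Phi(a)\equiv u_x(G+\Delta)v_x\equiv a$. ∎

Proposition C follows from 2.4, 2.5 and 2.6.

## 3. The commutative quotient

### 3.1 Construction

We prove Proposition A(2) from (F3) and CH in $V$. The argument is of the kind used in [ShSt] and [BrDo].

Partition $\omega$ into intervals $I_n$ of size $2^{n^2}$. In $V$, enumerate as $(S_\alpha,U_\alpha)_{\alpha<\omega_1}$ all pairs of sequences of the following kind:

- $S_\alpha(n)$ is a set of at most $n+1$ subsets of $I_n$;
- $U_\alpha(n)$ is a set of at most $n+1$ partial functions from $I_n$ to $I_n$.

Still in $V$, we choose partitions $\mathcal E_\alpha(n)$ of $I_n$, and permutations $\pi_\alpha$ of $\omega$ preserving each $I_n$, with these properties.

1. $\log|\mathcal E_\alpha(n)|=o(n^2)$.
2. If $\beta<\alpha$, then for almost all $n$ the partition $\mathcal E_\alpha(n)$ refines $\mathcal E_\beta(n)$, and $\pi_\alpha[C]=\pi_\beta[C]$ for every $C\in\mathcal E_\beta(n)$.
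3. For $Z\in S_\alpha(n)$, both $Z$ and $\pi_{\alpha+1}^{-1}[Z]$ are unions of cells of $\mathcal E_{\alpha+1}(n)$.
4. For almost all $n$ there is a cell $\{i_n\}\in\mathcal E_{\alpha+1}(n)$ such that no member of $U_\alpha(n)$ sends $i_n$ to $\pi_{\alpha+1}(i_n)$.

Start with the trivial partitions and the identity.

At a successor step, (1) provides for large $n$ a cell $C\in\mathcal E_\alpha(n)$ with more than $n+1$ elements. Pick $i_n\in C$, and alter $\pi_\alpha$ within $C$ to obtain the inequality in (4). Then refine the partition by the at most $2n+3$ sets required in (3) and (4). This preserves (1).

At a limit step choose $\alpha_j$ increasing to $\alpha$, and increasing integers $N_j$. Take $N_j$ so large that, for $n\ge N_j$, (2) holds among $\alpha_0,\dots,\alpha_j$ and $\log|\mathcal E_{\alpha_j}(n)|\le n^2/(j+1)$. Use the data of stage $\alpha_j$ for $N_j\le n<N_{j+1}$.

### 3.2 The automorphism

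Pass to the final model. By (F3) and (3), every $Z\subseteq\omega$ has an $\alpha$ such that $Z\cap I_n$ is a union of cells of $\mathcal E_\alpha(n)$ for almost all $n$. By (2), the class of $\pi_\alpha[Z]$ modulo finite sets does not depend on the choice of such an $\alpha$. This defines an embedding $\Psi$ of $\mathcal P(\omega)/\mathrm{fin}$ into itself. It is onto, by (F3) and the second half of (3).

Suppose that $\Psi$ is induced by a bijection $\tau$ between cofinite sets. By (F3) there is $\alpha$ with $\tau\cap(I_n\times I_n)\in U_\alpha(n)$ for all $n$. By (4), $\tau(i_n)\ne\pi_{\alpha+1}(i_n)$ for almost all $n$.

We can therefore choose an infinite set $Z$ of points $i_n$ whose images under $\tau$ and $\pi_{\alpha+1}$ are disjoint. But $\Psi$ sends the class of $Z$ to that of $\pi_{\alpha+1}[Z]$. This contradiction completes the proof of Proposition A. ∎

## Appendix. Borel conditions in the iteration

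The material here is a version of the standard analysis of definable proper iterations; see [JuSh] and [Za]. We prove the form used in §1.

### A1 Schemes

Let $\mathbb P$ be the countable support iteration of $\mathbb Q$ of length $\omega_2$. A *scheme* on a countable set $S\subseteq\omega_2$ is a sequence $g=(g_\beta)_{\beta\in S}$ of Borel functions
$$g_\beta:(\omega^\omega)^{S\cap\beta}\to\mathbb Q.$$
Its set of *points* is
$$[g]=\{\bar x\in(\omega^\omega)^S:x_\beta\in[g_\beta(\bar x{\upharpoonright}\beta)]\text{ for all }\beta\in S\}.$$
The names $g_\beta(\bar m{\upharpoonright}(S\cap\beta))$ form a condition $p_g\in\mathbb P$ with support $S$. It forces $\bar m{\upharpoonright}S\in[g]$.

Now let $M\prec H(\chi)$ be countable, with $\chi$ large and $\mathbb P\in M$, and let $S=M\cap\omega_2$. For $\beta\in S\cup\{\omega_2\}$, call $\bar x\in(\omega^\omega)^{S\cap\beta}$ *generic* if it is the sequence of generic reals of a filter $H_{\bar x}\subseteq\mathbb P_\beta\cap M$ which is generic over $M$.

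The filter is recovered by recursion. A condition $q$ belongs to it exactly when $x_\gamma\in[q(\gamma)]$ for all $\gamma\in S\cap\beta$, where the name $q(\gamma)$ is evaluated by $H_{\bar x\upharpoonright\gamma}$. Thus $H_{\bar x}$, the values of names for reals, and truth in $M[H_{\bar x}]$ are all Borel in $\bar x$.

The same recursion describes a true generic filter $H$, and conditions in $M$ have their supports in $S$. So if $\bar m{\upharpoonright}S$ is generic in the present sense, its filter is $H\cap M$. In that case the names in $M$ for reals have the same values under both filters.

### A2 Lemma

*For $M$ and $S$ as above and $p\in\mathbb P\cap M$, there is a scheme $g$ on $S$ such that every $\bar x\in[g]$ is generic and $p\in H_{\bar x}$.*

This property of $g$ is $\mathbf\Pi^1_1$, so it persists in forcing extensions.

### A3 One step

Let $N$ be a countable transitive model of enough set theory, given with an enumeration, and let $r\in\mathbb Q\cap N$. *There is a condition $r'$ stronger than $r$, obtained in a Borel way from these data, all of whose points are $\mathbb Q$-generic over $N$.*

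For Mathias forcing, let $r=(s,A)$. Meet the dense sets of $N$ in order, obtaining a generic real $s\cup B$. Every infinite subset of a Mathias real over $N$ is again one [Ma], so $r'=(s,B)$ works.

For Laver forcing, let $D\in N$ be dense and open. Inside $N$, every tree has a subtree $r^*$ with the same stem such that each branch has an initial segment $t$ with $r^*_t\in D$. Here $r^*_t$ is the part of $r^*$ comparable with $t$. This is the usual rank argument, and the conclusion is absolute because it asserts well-foundedness. The standard fusion through the dense sets of $N$ gives $r'$.

In both constructions we always take the first suitable object in the enumeration, so they are Borel.

### A4 Proof of A2

We prove the following by induction on $\beta\in S\cup\{\omega_2\}$.

> Let $\gamma\in S\cap\beta$, and let $g$ be a scheme on $S\cap\gamma$ with only generic points. Let $\bar x\mapsto p(\bar x)\in\mathbb P_\beta\cap M$ be Borel on $[g]$, with $p(\bar x){\upharpoonright}\gamma\in H_{\bar x}$. Then $g$ extends to a scheme on $S\cap\beta$ whose points $\bar y$ are generic and satisfy $p(\bar y{\upharpoonright}\gamma)\in H_{\bar y}$.

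The lemma is the case $\gamma=0$, $\beta=\omega_2$.

Suppose that $\beta=\beta_0+1$. If $\gamma<\beta_0$, first extend the scheme to $S\cap\beta_0$ by induction. At each of its points $\bar x$, apply A3 to the transitive collapse of $M[H_{\bar x}]$ and to the value of the last coordinate of $p(\bar x{\upharpoonright}\gamma)$. This defines $g_{\beta_0}$ at these points. Elsewhere give it the trivial value.

Suppose that $\beta$ is a limit. Choose $\gamma=\gamma_0<\gamma_1<\cdots$ cofinal in $S\cap\beta$, and list the dense open subsets of $\mathbb P_\beta$ in $M$ as $(D_n)$. Put $p_0=p$.

Assume that the scheme is defined on $S\cap\gamma_n$, and that $p_n{\upharpoonright}\gamma_n\in H_{\bar x}$ at each of its points $\bar x$. Let $p_{n+1}(\bar x)$ be the first member of $D_n\cap M$ which is stronger than $p_n$ and whose restriction to $\gamma_n$ lies in $H_{\bar x}$. Such a member exists by genericity. By induction, extend the scheme to $S\cap\gamma_{n+1}$ so that its filters contain $p_{n+1}{\upharpoonright}\gamma_{n+1}$.

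At a point $\bar y$ of the union of these schemes, the conditions $p_n$ generate a filter which is generic over $M$ and contains $p_0$. Its restriction to $\gamma_n$ is generic and is contained in $H_{\bar y\upharpoonright\gamma_n}$, so the two are equal. Its sequence of generic reals is therefore $\bar y$. ∎
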